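\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Actions without rational fixed points]{Cyclic group actions on affine space without rational fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14R20, 14R10, 14R25, 14G05}
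\keywords{fixed point, rational point, affine fibration, stably polynomial ring}

\begin{abstract}
Let $G$ be a finite $\ell$-group acting on an affine space over a field $k$ of characteristic different from $\ell$. Serre asked whether $G$ must fix a $k$-rational point.

We show that the answer is negative for every prime $\ell$. In particular, for every odd prime $p$ there is a polynomial involution of an affine space over $\F_p(t)$ with no rational fixed point, although it has a fixed point over every completion of $\F_p(t)$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $k$ be a field, let $\ell$ be a prime invertible in $k$, and let $G$ be a finite $\ell$-group acting algebraically on $\A^N_k$. If $k$ is finite, then $G$ fixes a rational point, because $\ell$ does not divide the cardinality of $k^N$. By specialization the same holds if $k$ is algebraically closed. Serre asked in \cite[\S1]{Se} whether it holds over every field.

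Several positive results are known. Esnault and Nicaise \cite{EN} treated henselian discretely valued fields of characteristic $0$ whose residue field is either algebraically closed of characteristic $\neq\ell$, or finite of order $\equiv1\bmod\ell$. Haution \cite{Ha} treated $r$-special fields, where $r$ is a prime invertible in $k$, and perfect fertile fields for $N=3$. To our knowledge, no counterexample was known over any field.

Our main result, Theorem \ref{main}, gives counterexamples over rational function fields of characteristic $p\neq\ell$. For $p$ odd, the group $\Z/\ell$ acts without rational fixed points on some affine space over $\F(t)$, where $\F$ is any perfect field of characteristic $p$ containing the $\ell$-th roots of unity. For $p=2$ we also require the $15$-th roots of unity. When $\F$ is finite, the fixed locus violates the Hasse principle (Corollary \ref{hasse}). The construction uses the imperfection of the field, so it does not decide the question over $\mathbb{Q}$ or over other perfect fields. We do not try to make $N$ small.

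A pair $(Y,f)$, consisting of a closed subscheme $Y=\{u_1=\dots=u_c=0\}\subseteq\A^n$ and a function $f$, determines the hypersurface $f+\sum u_iv_i=0$. Theorem \ref{criterion} shows that this hypersurface becomes an affine space after adding variables, provided that the pair can be reduced to the empty one by certain elementary moves. We apply this to a product of two pairs. The first is a polynomial which has no rational zero and behaves like a $p$-torsion object. The second is built from isogenies of tori, behaves like an $\ell$-torsion object, and carries an action of $\Z/\ell$ with exactly one rational fixed point.

The proof borrows ideas from several sources. The criterion rests on Asanuma's theorem on affine fibrations \cite{As1}, combined with Danielewski's fiber product trick \cite{Da} and affine modifications \cite{KZ}. Stably polynomial rings were used to construct non-linearizable actions in \cite{As2}. Our moves imitate Whitehead's collapses \cite{Wh} and the defining relation of the Grothendieck ring with exponentials \cite{CL}. Playing two primes against each other to remove fixed points goes back to Conner and Floyd \cite{CF}. Lemma \ref{self} adapts an argument of Thomason \cite{Th}, and Lemma \ref{transfer} is an elementary form of the transfer argument used for inseparable extensions in \cite{EK}.

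Section 1 recalls affine fibrations and pinchings. The criterion is proved in Section 2. In Section 3 we develop the tools needed to check its hypothesis, and in Section 4 we construct the actions.

All schemes are separated and of finite type over $k$, and may be non-reduced. The field $k$ is arbitrary until Proposition \ref{frobenius}.

\section{Preliminaries}

\subsection{Affine fibrations}

We say that $X$ is \emph{stably trivial} if $X\times\A^m\simeq\A^N$ for some $m,N$. We use the following theorem of Asanuma \cite[Theorem 3.4 and Corollary 3.5]{As1}. Let $X$ be a regular integral affine scheme, and let $W\to X$ be a flat affine morphism of finite type whose fiber over every point $x\in X$ is $\A^d_{\kappa(x)}$. Then, for some $m$, $W\times\A^m$ is $X$-isomorphic to a vector bundle over $X$.

\begin{lemma}\label{compare}
Let $g\colon X_i\to\A^1$, $i=1,2$, be smooth affine morphisms. Suppose that, after multiplying the $X_i$ by affine spaces, their fibers over $0$ are isomorphic and non-empty, and their restrictions to $\Gm$ are isomorphic to $\Gm\times\A^d$ over $\Gm$. If $X_1$ is stably trivial, then so is $X_2$.
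\end{lemma}

\begin{proof}
Perform the multiplications and let $X_0$ be the common special fiber. Let $I$ be the ideal of the diagonal $\Delta\subseteq X_0\times X_0$ in $X_1\times_{\A^1}X_2$, and put $W=\Spec\cO(X_1\times_{\A^1}X_2)[I/g]$.

Locally along $\Delta$ we have $I=(g,y_1,\dots,y_d)$, where the $y_j$ define an \'etale map to $X_1\times\A^d$. There $W$ is the base change of the endomorphism $y\mapsto gy$ of $X_1\times\A^d$. So $W\to X_1$ is smooth, and its fibers over $X_0$ are affine spaces. The other fibers are affine spaces by hypothesis. The same applies to $W\to X_2$.

By Asanuma's theorem there are vector bundles $E_i\to X_i$ with isomorphic total spaces. If $X_1\times\A^m$ is an affine space, then so is $E_1\times\A^m\simeq E_2\times\A^m$, by the Quillen--Suslin theorem. The pullback of the bundle $E_2$ to this affine space is trivial. Restricting to the zero section shows that $E_2$ is trivial, and the lemma follows.
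\end{proof}

\subsection{Pinchings and fixed schemes}\label{pinch}

Let $Y_0$ be a closed subscheme of an affine scheme $Y$, and let $Y_0\to Z$ be a finite morphism to an affine scheme. The \emph{pinching}
$$Y\cup_{Y_0}Z=\Spec\bigl(\cO(Y)\times_{\cO(Y_0)}\cO(Z)\bigr)$$
is of finite type. It contains $Z$ as a closed subscheme with complement $Y\setminus Y_0$, and it receives a finite morphism from $Y$, see \cite{Fe}.

If $k$ contains a primitive $\ell$-th root of unity, an action of $G=\Z/\ell$ on an affine scheme $Y$ amounts to a $\Z/\ell$-grading of $\cO(Y)$. The ideal of the fixed scheme $Y^G$ is generated by the homogeneous elements of nonzero degree. They generate it even as an algebra without unit, since multiplication by an invariant preserves degrees.

\section{Null pairs and stably trivial hypersurfaces}

\subsection{Pairs and collapses}

A \emph{pair} is a quasi-affine scheme $Y$ with a function $f\in\cO(Y)$, called its \emph{potential}. Morphisms of pairs preserve potentials. Subschemes carry the restricted potential, and products carry the sum of the potentials. Affine spaces and tori carry the zero potential unless another one is indicated. We put $S=(\Gm,s)$, where $s$ is the coordinate.

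\begin{definition}
A pair $(Y,f)$ is \emph{split} if $Y_\red\simeq Y'\times\A^1$ with $f$ the second projection. An affine pair $Y$ \emph{collapses elementarily} to a closed subscheme $Y_0$ if $Y\setminus Y_0$ is a principal open set $Y_g$ which is split or empty. We write $Y\searrow Y_0$ for a finite sequence of such steps.

We let $\approx$ be the equivalence relation on affine pairs generated by isomorphisms, collapses and $Y\approx Y\times\A^1$. A pair $Y$ is \emph{null} if $Y\approx\emptyset$.
\end{definition}

We extend $\approx$ to all pairs by Jouanolou's device \cite{Jo}. A \emph{model} of $Y$ is an affine scheme which is a torsor over $Y$ under a stably trivial vector bundle of constant rank. If $Y$ is covered by affine open sets $Y_{g_i}$, then $\{\sum g_iw_i=1\}\subseteq Y\times\A^n$ is a model. The fiber product of two models is a stably trivial vector bundle over each of them, so all models are equivalent. Two pairs are declared equivalent if their models are. A split pair is null, and the product of a null pair with any pair is null.

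\begin{lemma}\label{basic}
Let $(Y,f)$ be an affine pair.
\begin{enumerate}[(i)]
\item For $u_1,\dots,u_c\in\cO(Y)$ we have $(Y\times\A^c,f+\sum u_iv_i)\searrow\{u_1=\dots=u_c=0\}\times\A^c$.
\item If $Y\searrow Y_0$ and $Y_0\to Z$ is a finite morphism of affine pairs, then $Y\cup_{Y_0}Z\searrow Z$.
\item $Y$ is null if and only if there are $m\geq0$ and an affine pair $Y_1$ with $Y_1\searrow Y\times\A^m$ and $Y_1\searrow\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), remove the sets $u_i\neq0$ in turn. On each of them the potential can replace the coordinate $v_i$.

For (ii), the function $g$ used in a step may be replaced by a power vanishing on the scheme $Y_0$. It then extends by zero to $Z$.

For (iii), it suffices to check that the stated property is invariant under the generators of $\approx$. The only case needing an argument is that $Y\searrow Y'$ and $Y'$ has the property, say with $m$ and $Y_1$. By (ii), the union of $Y\times\A^m$ and $Y_1$ along $Y'\times\A^m$ collapses to both of them. So $Y$ has the property.
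\end{proof}

\begin{lemma}\label{excision}
If $Y$ is a null closed subscheme of a pair $(X,f)$, then $X\approx X\setminus Y$.
\end{lemma}

\begin{proof}
Passing to a model, we may assume that $X$ is affine. Let $m$ and $Y_1$ be as in Lemma \ref{basic}(iii). Replacing $X$ by $(X\times\A^m)\cup_{Y\times\A^m}Y_1$, we may assume that $Y\searrow\emptyset$. Let $g_1,\dots,g_n$ generate the ideal of $Y$, and consider
$$Z=\bigl(X\times\A^n\times\A^1,\ f+\lambda(\textstyle\sum g_iw_i-1)\bigr).$$
By Lemma \ref{basic}(i), $Z$ collapses to the product of $\A^1$ with a model of $X\setminus Y$.

On the other hand, removing the sets $\lambda g_i\neq0$ in turn collapses $Z$ to $\{\lambda=0\}\cup(Y\times\A^n\times\A^1)$. If $h_j$ are lifts of the functions used to collapse $Y$, then the functions $\lambda h_j$ collapse this union to $\{\lambda=0\}=X\times\A^n$.
\end{proof}

In particular, a pair is null if it has a finite filtration by closed subsets with null differences.

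\subsection{The hypersurface of a pair}

We call $(Y,f)$ \emph{non-critical} if $df\neq0$ in $\Omega_{Y_\red/k}\otimes\kappa(y)$ for every $y\in Y$. This condition holds at $y$ as soon as it holds on some reduced locally closed subscheme through $y$, for instance on a split one.

Given a closed embedding $Y\subseteq\A^n$, choose generators $u_1,\dots,u_c$ of its ideal and a lift of $f$, and put
$$H(Y\subseteq\A^n)=\{f+\textstyle\sum u_iv_i=0\}\subseteq\A^{n+c}.$$
Changing the lift amounts to translating the $v_i$, and adding a redundant generator multiplies $H$ by $\A^1$. So $H$ is well defined up to affine space factors. If $Y$ is non-critical, the differential of the equation vanishes nowhere and $H$ is smooth.

\begin{theorem}\label{criterion}
Let $Y\subseteq\A^n$ be a non-critical null affine pair. Then $H(Y\times\{0\}\subseteq\A^n\times\A^m)$ is stably trivial for all large $m$.
\end{theorem}

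\begin{proof}
Call a non-critical affine pair \emph{good} if its hypersurface is stably trivial for some embedding.

Suppose that $H=H(Y\subseteq\A^n)$ is stably trivial. Adding a coordinate $\mu$ which vanishes on $Y$ gives the hypersurface $f+\sum u_iv_i+\mu\nu=0$. This is stably trivial by Lemma \ref{compare}, applied over the $\mu$-line with the constant family $H\times\A^1$ as $X_1$. Over any base ring, two closed embeddings of a scheme in affine spaces differ by an automorphism once enough zero coordinates are added. Hence a good pair satisfies the conclusion of the theorem for every embedding. It follows that $Y$ is good if and only if $Y\times\A^1$ is. The empty pair is good.

Next let $g\in\cO(Y)$ and $Y_0=\Spec\cO(Y)/(g)$. Assume that $Y_0$ is non-critical, and that $Y_g$ is either empty, or reduced and split. We claim that $Y$ is good if and only if $Y_0$ is. Embed $Y$ in $\A^n$ with $g$ as first coordinate and with many zero coordinates. Consider the families
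$$H(Y\subseteq\A^n)\times\A^1\qquad\text{and}\qquad H(Y_0\subseteq\A^n)=\{f+\textstyle\sum u_iv_i+gv_0=0\}$$
over the $g$-line. They have the same special fiber, and they are smooth along it because $Y_0$ is non-critical. Over $\Lambda=k[g^{\pm1}]$ the second family is an affine space, as we can solve for $v_0$.

For the first family, write $Y_g=Y'\times\A^1$. The unit $g$ comes from $Y'$, since $Y'$ is reduced. After an automorphism of $\A^{n-1}_\Lambda$, the embedding of $Y_g$ is therefore the product of an embedding of $Y'$ with $\A^1$. Up to affine space factors, the equation becomes $s+\sum u'_iv_i=0$ with the $u'_i$ independent of the coordinate $s$. This is an affine space over $\Lambda$. The claim now follows from Lemma \ref{compare}.

Applying the claim to nilpotent functions shows that a non-critical pair is good if and only if its reduction is. Hence goodness is invariant under elementary collapses between non-critical pairs. Finally, take $Y_1$ as in Lemma \ref{basic}(iii). Every pair occurring in its two collapses is a union of split strata and possibly of $Y\times\A^m$, so it is non-critical. Thus $Y$ is good.
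\end{proof}

\section{Stably null pairs}

\subsection{Exact classes and cylinders}

\begin{definition}
A class $\cC$ of pairs, closed under isomorphism, is \emph{exact} if the following hold.
\begin{enumerate}[(1)]
\item $\cC$ contains the null pairs and is stable under products with arbitrary pairs.
\item If $Y\times\A^1\in\cC$, then $Y\in\cC$.
\item If $Y$ is closed in $X$ and two of $X$, $Y$, $X\setminus Y$ lie in $\cC$, then so does the third.
\end{enumerate}
We let $\cN$ be the class of pairs $Y$ such that $Y\times S^m$ is null for some $m$. We let $\cN^+$ be the class of pairs $Y$ such that $(Y\times\A^m)\sqcup Y'\in\cN$ for some $m$ and some pair $Y'$.
\end{definition}

If $\cC$ is exact, then so is $\{Y\mid N\times Y\in\cC\}$ for any pair $N$. Applying (3) to the split pair $Y\times(\A^1,s)$ shows that $Y\in\cC$ if and only if $Y\times S\in\cC$.

\begin{lemma}
The classes $\cN$ and $\cN^+$ are exact.
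\end{lemma}

\begin{proof}
Only (3) needs a proof. Put $O=X\setminus Y$. For $\cN$, we may multiply by a power of $S$ and assume that two of the three pairs are null. If $Y$ is one of them, Lemma \ref{excision} applies. Otherwise consider
$$Z=(X\times\{0\})\cup(Y\times\A^1)\subseteq X\times(\A^1,s).$$
It has a split closed subset with complement $O$, so it is null. Removing $X\times\{0\}$ shows that $Y\times S$ is null.

For $\cN^+$, multiply by an affine space, and denote by primes the pairs that complete the two given ones to members of $\cN$. If $Y,O\in\cN^+$, then $X\sqcup Y'\sqcup O'\in\cN$. If $X,Y\in\cN^+$, remove from $(X\sqcup X')\sqcup(Y\sqcup Y')$ the closed set formed by $Y'$ and the copy of $Y$ in $X$. This gives $O\sqcup X'\sqcup Y\in\cN$. The last case is the same, with the roles of $Y$ and $O$ exchanged.
\end{proof}

The \emph{cylinder} of a finite morphism of pairs $\varphi\colon Z\to(Y,f)$ is the pair
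$$C(\varphi)=\bigl(\Spec_Y(\cO_Y\oplus s\,\varphi_*\cO_Z[s]),\ f+s\bigr).$$
It is $Z\times\A^1$ with $Z\times\{0\}$ pinched to $Y$. So it contains $Y$ as a closed subscheme with complement $Z\times S$. Its formation commutes with base change on $Y$. If $\varphi$ induces an isomorphism of the reductions, then $C(\varphi)$ is split.

\begin{lemma}\label{cyl}
Let $\cC$ be exact. Let $\varphi\colon Z\to Y$ be a finite morphism of pairs inducing an isomorphism of the reductions over the complement of a closed subscheme $Y_0$, and let $\varphi_0$ be its restriction over $Y_0$.
\begin{enumerate}[(i)]
\item If two of $Z$, $Y$, $C(\varphi_0)$ lie in $\cC$, then so does the third.
\item Suppose that $\varphi_0$ also induces an isomorphism of the reductions. Then $Z\in\cC$ if and only if $Y\in\cC$. If moreover $Y$ is affine and $Z$ is null, then $Y$ is null.
\item The finite morphisms whose cylinder lies in $\cC$ are stable under composition.
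\end{enumerate}
\end{lemma}

\begin{proof}
The pair $C(\varphi_0)$ is closed in $C(\varphi)$ with split complement. This gives (i) and the first assertion of (ii).

For the second assertion, multiply by an affine space and choose $Z_1$ collapsing to both $Z$ and $\emptyset$. Then $Y_1=Z_1\cup_ZY$ collapses to $Y$. The cylinder of $Z_1\to Y_1$ is split over each of $Y_1\setminus Y$, $Y\setminus Y_0$ and $Y_0$, so it is null. It collapses to $Y_1$ by means of the functions $sh_j$, where the $h_j$ collapse $Z_1$ to $\emptyset$.

For (iii), apply (i) to the natural map $C(\psi_2)\to C(\psi_1\circ\psi_2)$. It is an isomorphism over $s\neq0$ and restricts to $\psi_1$ over the target of $\psi_1$.
\end{proof}

\begin{lemma}\label{self}
If $N\in\cN^+$ and $\psi$ is a finite endomorphism of a pair $Z$, then $N\times C(\psi)\in\cN$.
\end{lemma}

\begin{proof}
We may assume that $N\sqcup N'\in\cN$. Then $(N\times Z)\sqcup(N'\times Z)$ lies in $\cN$, and so does the cylinder of its endomorphism $(\mathrm{id}\times\psi)\sqcup\mathrm{id}$. This cylinder is the disjoint union of $N\times C(\psi)$ and a split pair.
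\end{proof}

\subsection{Coprime degrees}

We let $M_d$ be the cylinder of the map $\A^1\to\A^1$, $z\mapsto x=z^d$.

\begin{lemma}\label{coprime}
If $a$ and $b$ are coprime, then $M_a\times M_b\in\cN$.
\end{lemma}

\begin{proof}
The pair $(M_d\times\A^1,s+\lambda x)$ collapses to its split fiber over $x=0$, so it is null. It has three strata: $\{\lambda=0\}=M_d$, the split pair $\{\lambda\neq0,s=0\}$, and $M'_d\times S$, where $M'_d=(\Gm\times\A^1,\lambda z^d)$. Hence $M_d$ and $M_d'$ lie in the same exact classes, and it suffices to treat $M'_a\times M'_b$.

The potential of this pair is $\lambda x^a+\mu y^b$. Choose integers with $am-bn=1$, put $\lambda=\kappa\eta^{am}$ and $\mu=-\kappa\eta^{bn}$, and rescale $x,y$. This gives $M'_a\times M'_b\simeq\Gm\times N$, where
$$N=\bigl(\Gm\times\A^2,\ \kappa(x^a-y^b)\bigr).$$

We need an elementary fact. If $g_1,g_2$ generate the ideal $(\xi_1,\xi_2)$ of $k[\xi_1,\xi_2]$, then $g=Q\xi$ for an invertible matrix $Q$. Indeed, for any $Q$ with $g=Q\xi$, the determinant is congruent to a nonzero constant modulo $(g_1,g_2)$. Adding multiples of $(\xi_2,-\xi_1)$ to the rows of $Q$ changes it by an arbitrary element of this ideal.

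We may assume that $a$ is invertible in $k$. Let $e(x)=1+x+\dots+x^{a-1}$ and
$$g_0=x^a-y^b,\qquad g_1=y-1,\qquad g_2=we(x)-1.$$
We have $g_0\equiv x^a-1\bmod g_1$ and $(x^a-1,g_2)=(x-1,w-1/a)$. So an invertible matrix transforms $(g_0,g_1,g_2)$ into a coordinate system of $\A^3$. After the dual change of the $\kappa_i$, the pair
$$\Omega=\bigl(\A^3\times(\A^3\setminus\{0\}),\ \kappa_0g_0+\kappa_1g_1+\kappa_2g_2\bigr)$$
is visibly a union of split strata, hence null. Its closed subset $\kappa_1=\kappa_2=0$ is $N\times\A^1$. It remains to show that the complement lies in $\cN$.

In the complement, the part $g_0\neq0$ is split by $\kappa_0$. What is left is the product of the $\kappa_0$-line with
$$\bigl(\{x^a=y^b\}\times\A^1\times(\A^2\setminus\{0\}),\ \kappa_1g_1+\kappa_2g_2\bigr).$$
By Lemma \ref{cyl}(ii), we may replace the curve by its normalization $z\mapsto(z^b,z^a)$. Then $g_1=z^a-1$ and $g_2=we(z^b)-1$ generate the ideal $(z-1,w-1/a)$. So the resulting pair is null for the same reason as $\Omega$.
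\end{proof}

\begin{lemma}\label{transfer}
Let $(N,f)$ be an affine pair, let $u\in\cO(N)$, and let $N'=\{z^d=u\}\subseteq N\times\A^1$. If $N'$ and $N\times M_d$ lie in $\cN^+$, then so does $N$.
\end{lemma}

\begin{proof}
Put
$$Z=\bigl(N\times\A^2,\ f+\lambda(z^d-u)\bigr),\qquad Y=\bigl(N\times\A^2,\ f+\lambda(x-u)\bigr).$$
By Lemma \ref{basic}(i), they collapse to $N'\times\A^1$ and $N\times\A^1$ respectively. In particular $Z\in\cN^+$. The formula $x=z^d$ defines a finite morphism $Z\to Y$. Let $Z_0$ and $Y_0$ be the subschemes $\lambda=0$.

The cylinder $C(Z_0\to Y)$ contains the closed subscheme $C(Z_0\to Y_0)=N\times M_d$, with split complement $Y\setminus Y_0$. So it lies in $\cN^+$. The finite morphism
$$Y\sqcup C(Z_0\to Z)\longrightarrow C(Z_0\to Y)$$
is an isomorphism over $s\neq0$, and over $Y$ it is $Y\sqcup Z\to Y$. The cylinder of the latter map has a split closed subset with complement $Z\times S$, so it lies in $\cN^+$. By Lemma \ref{cyl}(i), $Y\sqcup C(Z_0\to Z)\in\cN^+$. Hence $Y\in\cN^+$, and so $N\in\cN^+$.
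\end{proof}

\begin{proposition}\label{frobenius}
Let $k$ have characteristic $p>0$, let $q$ be a power of $p$, and let $\Phi=(\A^1,y^q)$. Let $T$ be a torus which splits after successively adjoining roots of orders prime to $p$. For a prime $\ell\neq p$, let $[\ell]_T$ be the $\ell$-th power map of $T$. Then $\Phi\times C([\ell]_T)\in\cN^+$.
\end{proposition}

\begin{proof}
Let $\cC$ be the exact class $\{Y\mid\Phi\times Y\in\cN^+\}$. We first show that $M_d\in\cC$ whenever $p\nmid d$.

Let $N$ be the cylinder of $\Phi\to(\A^1,u)$, $u=y^q$, and let $N'=\{z^q=u\}\subseteq N\times\A^1$. Setting $z=y$ gives a finite morphism from the split pair $\Phi\times(\A^1,s)$ to $N'$. It induces isomorphisms of the reductions over $s=0$ and over $s\neq0$. So $N'\in\cN$. Also $N\times M_d\times M_q\in\cN$ by Lemma \ref{coprime}. Lemma \ref{transfer} now gives $N\times M_d\in\cN^+$. Since $(\A^1,u)$ is null, we obtain $\Phi\times M_d\in\cN^+$.

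The cylinder of $[\ell]_{\Gm}$ is the complement in $M_\ell$ of the split fiber over $0$, so it lies in $\cC$. On a split torus, the $\ell$-th power map is a composition of maps that change one coordinate at a time. So the split case follows from Lemma \ref{cyl}(iii).

In general, let $k_0=k$ and $k_{i+1}=k_i[z]/(z^{d_i}-u_i)$ with $p\nmid d_i$, and suppose that $k_n$ splits $T$. Regard $N_i=\Phi\times C([\ell]_T)\times\Spec k_i$ as a pair over $k$. Then $N_n\in\cN^+$ by the split case, and $N_i\times M_{d_i}\in\cN^+$ by the first step. Lemma \ref{transfer} and descending induction give $N_0\in\cN^+$.
\end{proof}

\section{Actions without rational fixed points}

In this section $p$ and $\ell$ are distinct primes, and $\F$ is a perfect field of characteristic $p$ containing a primitive $\ell$-th root of unity $\zeta$. If $p=2$, we assume that $\F$ also contains the $15$-th roots of unity. We put $k=\F(t)$ and $G=\Z/\ell$. We let $q=p$ if $p$ is odd and $q=4$ if $p=2$. A \emph{$G$-pair} is an affine pair with a $G$-action preserving the potential. Nullity always refers to the underlying pair.

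\subsection{A polynomial without rational zeros}

The following polynomial is modeled on the forms of the affine line in \cite{Ru}.

\begin{lemma}\label{poly}
If $P\in k[z]$ has no root in $k$, then
$$F(y,z,w)=y^q+w+P(z)^q\,(tw^q+t^2)$$
has no zero in $k^3$.
\end{lemma}

\begin{proof}
Suppose that $(y,z,w)$ is a zero, and put $\sigma=-P(z)\neq0$. Then
$$w=(-y)^q+(\sigma w)^qt+\sigma^qt^2.$$
Write $w=g/h$ with $g,h\in\F[t]$ and $n=\max(\deg g,\deg h)$ minimal. As $\F$ is perfect, $gh^{q-1}=\sum_{i=0}^{q-1}g_i^qt^i$ with $g_i\in\F[t]$. The nonzero summands have distinct degrees, so $q\deg g_i+i\leq qn$. Thus $\deg g_i<n$ for $i\geq1$.

The elements $1,t,\dots,t^{q-1}$ are linearly independent over $k^q$, and $q\geq3$. Comparing the two expressions for $w$ gives $g_1/h=\sigma w$ and $g_2/h=\sigma\neq0$. Hence $w=g_1/g_2$, contradicting the minimality of $n$.
\end{proof}

Since $\partial F/\partial w=1$, the morphism $F\colon\A^3\to\A^1$ is smooth. The pair $(\A^3,F)$ is the product of $\Phi$ with another pair. If $z_0$ is a root of $P$ in a $k$-algebra, then $F(0,z_0,w)=w$.

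\subsection{A pair built from tori}

\begin{lemma}\label{tori}
There exist a $G$-pair $B$, a polynomial $P\in k[z]$ without roots in $k$, a vector space $E$, and a fiberwise linear lift of the action to $B\times E$, with the following properties.
\begin{enumerate}[(i)]
\item $\Phi\times B$ is null.
\item $B^G=B_o\sqcup R_B$, where $B_o$ is supported at a rational point $o$ at which the potential vanishes, and $P$ has a root in $\cO(R_B)$.
\item $G$ acts trivially on $\{o\}\times E$. Over each connected component of $R_B$, the fixed scheme of $B\times E$ is a trivial vector bundle of rank less than $\dim E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $r\in\{2,3,5\}\setminus\{p,\ell\}$. Let $T_0$ be the norm one torus of $L=k(\vartheta)$, where $\vartheta^r=t$. It splits after adjoining $\vartheta$ and the $r$-th roots of unity. For $p$ odd the latter are obtained by quadratic extensions, and for $p=2$ they lie in $\F$. So Proposition \ref{frobenius} applies to the powers of $T_0$.

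The $\ell$-th roots of unity of $L$ lie in $k$, and $r\neq\ell$. Hence $1$ is the only rational point of $T_0[\ell]$. The element $c=(1-\vartheta)^r/(1-t)\in T_0(k)$ has a simple pole at each root of $(1-\vartheta^r)/(1-\vartheta)$, so it is not an $\ell$-th power. Thus the finite \'etale scheme
$$R_0=(T_0[\ell]\setminus\{1\})\sqcup\{x\in T_0\mid x^\ell=c\}$$
has no rational point. Choose a primitive element in each of its residue fields, and let $P$ be the product of their minimal polynomials.

Let $G$ act by cyclic permutation on
$$T=\{x\in T_0^\ell\mid x_1\cdots x_\ell=1\},\qquad T'=\{x\in T_0^\ell\mid x_1\cdots x_\ell=c\}.$$
Then $T^G\sqcup T'^G=\{1\}\sqcup R_0$. The map $\varphi\colon T'\to T$, $(x_i)\mapsto(x_i^\ell/c)$, is finite and equivariant. If we forget the actions, it is isomorphic to the $\ell$-th power map of $T_0^{\ell-1}$.

Similarly, let $T_1=\{x\in\Gm^\ell\mid x_1\cdots x_\ell=1\}$, and let $J$ be the $G$-pair $C([\ell]_{T_1})$. The map $[\ell]_{T_1}$ sends all fixed points to $1$. So $j=(\zeta,\dots,\zeta)\in T_1\subseteq J$ is an isolated point of $J^G$, and the potential vanishes there. Pinching along $\varphi$ gives the $G$-pair
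$$D=(T'\times J)\cup_{T'\times\{j\}}T.$$
Up to nilpotents, $D^G$ is the disjoint union of $T^G$ and $T'^G\times(J^G\setminus\{j\})$. Thus $1\in T$ is an isolated point of $D^G$, and the other components map to $R_0$. As $R_0$ is \'etale, this holds with their scheme structure too.

By Lemma \ref{cyl}(i), an exact class which contains $J$ and $C(\varphi)$ contains $D$. Proposition \ref{frobenius} therefore gives $\Phi\times D\in\cN^+$. By Lemma \ref{self}, the exact class $\{Y\mid\Phi\times D\times Y\in\cN\}$ also contains $J$ and $C(\varphi)$. Hence $\Phi\times D^2\times S^m$ is null for some $m$.

Let $K$ be the union of the coordinate axes of $\A^\ell$, permuted cyclically, with potential $\sum x_i$. Its only fixed point is the origin. One axis is split, and its complement is a disjoint union of copies of $S$. So if $N\times S$ is null, then $N\times K$ is null. It follows that $B=D^2\times K^m$ satisfies (i) and (ii).

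For (iii), the map $\varphi$ and the projection $J\to T_1$, translated by $j^{-1}$, define an equivariant morphism $D\to T\times T_1$. Write it as $(\chi_1,\dots,\chi_\ell)$ with $\chi_i\colon D\to T_0\times\Gm$. The $\chi_i$ are permuted cyclically and have product $1$. Let $E_0$ be a faithful representation of $T_0\times\Gm$, and let a generator $\gamma$ of $G$ act on $D\times E_0$ by $(d,e)\mapsto(\gamma d,\chi_1(d)e)$. On each connected component of $D^G$, the map $\chi_1$ factors through a point of the \'etale scheme $(T_0\times\Gm)[\ell]$. This point is the identity only on the component of $1\in T$. So $E=E_0\oplus E_0$, with one summand for each factor $D$, has the required property.
\end{proof}

\subsection{From pairs to actions}

The next proposition produces an action whose fixed locus maps to the zero set of the potential on one chosen component of $Y^G$. The idea is to embed the other components in the chosen one.

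\begin{proposition}\label{glue}
Let $(Y,f)$ be a non-critical null $G$-pair with $Y^G=V_0\sqcup(R\times\A^1)$ as a scheme, where $V_0$ is an affine space. Put $F=f|_{V_0}$, and let $\tau$ be the coordinate of $\A^1$. Assume that the restriction $f_R$ of $f$ to $R\times\A^1$ does not depend on $\tau$, and that there is a closed embedding $\rho\colon R\times\A^1\to V_0$, with image $\Sigma$, such that
$$F\circ\rho=f_R+\tau.$$
Then there is a $G$-action on an affine space $W$ and a morphism $W^G\to\{F=0\}$. Every point of $\{F=0\}\setminus\Sigma$ with values in a field lifts to $W^G$ over that field.
\end{proposition}

\begin{proof}
Let $A=\cO(Y)$, and let $A'\subseteq A$ be the subalgebra of functions $a$ with $a|_{R\times\A^1}=(a|_{V_0})\circ\rho$. It contains the ideal $I$ of $Y^G$, and $A'/I=k[V_0]$. Choose an invariant $\theta\in A$ equal to $0$ on $V_0$ and to $1$ on $R\times\A^1$. Since $\rho$ is a closed embedding, $A=A'+A'\theta$. So $A'$ is finitely generated by the Artin--Tate lemma.

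By Subsection \ref{pinch}, $A'$ is generated by invariant lifts of the coordinates of $V_0$ and by finitely many homogeneous elements of nonzero degree. This gives a representation $V$ with $V^G=V_0$ and an equivariant surjection $k[V]\to A'$. We may add to $V$ any number of coordinates of nonzero degree mapping to $0$. Together with $\lambda=\theta$, we obtain a closed embedding $Y\subseteq V\times\A^1$.

Let $(a_i,b_i)$, $1\leq i\leq c$, be homogeneous generators of the module
$$\{(a,b)\in k[V]^2\mid a+b\theta=0\text{ in }A\}.$$
The $a_i$ vanish on $V_0$. The $b_i$ generate the annihilator of $A/A'$, which is the ideal of $\Sigma$ in $V$. Write $f=\alpha+\beta\theta$ with invariants $\alpha,\beta\in k[V]$. Then $\alpha|_{V_0}=F$ and $\beta\circ\rho=-\tau$. Define
$$X=\{\beta+\textstyle\sum b_iv_i=0\}\subseteq V\times\A^c,\qquad h=\alpha+\sum a_iv_i.$$
Giving $v_i$ the degree opposite to that of $(a_i,b_i)$ makes $(X,h)$ a $G$-pair. The scheme $X$ is the hypersurface of the split pair $(\Sigma,\beta)$. By Theorem \ref{criterion} it is smooth and stably trivial, once $V$ is large enough.

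We claim that $(X,h)$ is null and non-critical. Consider the pair
$$\widehat Y=\bigl(\{a_i+\lambda b_i=0\ \forall i\}\subseteq V\times\A^1,\ \alpha+\lambda\beta\bigr),$$
which contains $Y$ as a closed subscheme. Over $V\setminus\Sigma$ we have $A=A'$ locally, and $\widehat Y=Y$. Over $\Sigma$, the scheme $\widehat Y$ is $\Sigma\times\A^1$, while $Y$ is supported on $\Sigma\times\{0,1\}$. So $\widehat Y\setminus Y$ has support $\Sigma\times(\A^1\setminus\{0,1\})$ and potential $f_R+(1-\lambda)\tau$. It is split by $\tau$, and therefore $\widehat Y$ is null and non-critical.

By Lemma \ref{basic}(i), the affine space $V\times\A^c\times\A^1$ with potential
$$h+\lambda\bigl(\beta+\textstyle\sum b_iv_i\bigr)=\alpha+\lambda\beta+\sum(a_i+\lambda b_i)v_i$$
collapses to both $X\times\A^1$ and $\widehat Y\times\A^c$. Hence $(X,h)$ is null. A critical point of $h$ on $X$ would give a critical point of this potential, with $\lambda$ as Lagrange multiplier, and so a critical point of $\widehat Y$. This proves the claim.

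Choose $m$ such that $X\times\A^m$ is an affine space, and apply Theorem \ref{criterion} to the pair $(X\times\A^m,h)$ embedded in itself. For large $n$, and after increasing $m$,
$$W=\{h+\mu_1\nu_1+\dots+\mu_n\nu_n=0\}\subseteq X\times\A^m\times\A^{2n}$$
is an affine space. Let $G$ act trivially on $\A^m$, with degree $1$ on the $\mu_j$ and with degree $-1$ on the $\nu_j$.

On $W^G$ the $\mu_j$ and $\nu_j$ vanish, and the projection $x\in V$ lies in $V_0$. There $h=F(x)$, so $W^G$ maps to $\{F=0\}$. Conversely, let $x\in\{F=0\}\setminus\Sigma$. Some $b_i(x)$ is nonzero, and this $b_i$ has degree $0$. Solving the equation of $X$ for $v_i$, with the remaining coordinates equal to $0$, gives a fixed point over $x$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $p\neq\ell$ be primes. Let $\F$ be a perfect field of characteristic $p$ containing the $\ell$-th roots of unity, and also the $15$-th roots of unity if $p=2$. Then, for some $N$, the group $\Z/\ell$ acts on $\A^N$ over $\F(t)$ without rational fixed points.
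\end{theorem}

\begin{proof}
Take $B$, $P$ and $E$ from Lemma \ref{tori}, and $F$ from Lemma \ref{poly}. Consider the $G$-pair
$$(\widetilde Y,f)=B\times E^n\times(\A^3,F)\times\A^1,$$
where $G$ acts on each copy of $E$ as in Lemma \ref{tori} and trivially on the last two factors. It is null because $\Phi\times B$ is a factor, and non-critical because $F$ is smooth.

Its fixed scheme is $Y_o\sqcup(R\times\A^1)$. Here $Y_o$ has reduction $V_0=E^n\times\A^3\times\A^1$, on which $f=F$. Over each connected component of $R_B$, the scheme $R$ is a trivial vector bundle of rank at most $n(\dim E-1)+3$. For large $n$ there is therefore a closed embedding $\iota\colon R\to E^n$. Let $z_0\in\cO(R)$ be a root of $P$, and put
$$\rho(\xi,\tau)=\bigl(\iota(\xi),\ (0,z_0(\xi),f(\xi)+\tau),\ \tau\bigr)\in V_0.$$
This is a closed embedding of $R\times\A^1$, and $F\circ\rho=f+\tau$.

It remains to remove the nilpotents of $Y_o$. The function $f-F$ is nilpotent on $Y_o$, and $F\colon V_0\to\A^1$ is smooth. By the infinitesimal lifting property there is a retraction $\pi\colon Y_o\to V_0$ with $F\circ\pi=f$. It is finite, so we can pinch along it. The action and the potential descend to $Y=\widetilde Y\cup_{Y_o}V_0$.

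The pair $Y$ is null by Lemma \ref{cyl}(ii). It is non-critical, being the union of $V_0$ and $\widetilde Y\setminus Y_o$. The rings $\cO(Y)$ and $\cO(\widetilde Y)$ have the same homogeneous elements of nonzero degree. By Subsection \ref{pinch} their fixed schemes have the same ideal, so $Y^G=V_0\sqcup(R\times\A^1)$.

Proposition \ref{glue} now gives a $G$-action on an affine space whose fixed locus maps to $\{F=0\}$. By Lemma \ref{poly}, this fixed locus has no rational point.
\end{proof}

\begin{corollary}
For $\F$ as in Theorem \ref{main}, every non-trivial finite $\ell$-group acts faithfully on some affine space over $\F(t)$ without rational fixed points. For $\ell=2$ this applies to $\F_p(t)$ for every odd prime $p$.
\end{corollary}

\begin{proof}
Let the group act through a quotient of order $\ell$, and take the product with a faithful representation.
\end{proof}

\begin{corollary}\label{hasse}
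If $\F$ is finite, the action constructed in Theorem \ref{main} has a fixed point over every completion $k_v$ of $k=\F(t)$.
\end{corollary}

\begin{proof}
We use the notation of the proof of Lemma \ref{tori}. If $L\otimes k_v$ is not a field, it contains at least $\ell^2$ roots of $x^\ell=1$, so $T_0[\ell](k_v)\neq\{1\}$. If it is a field, then $T_0(k_v)$ is a profinite abelian group with an open pro-$p$ subgroup and no $\ell$-torsion, so $c$ is an $\ell$-th power in it. In both cases $R_0(k_v)\neq\emptyset$. Hence $P$ has a root $z_0\in k_v$, and $F(0,z_0,0)=0$.

Since $R$ has no $k$-point, $\iota(R)$ misses the origin of $E^n$. So $\bigl(0,(0,z_0,0),0\bigr)$ is a $k_v$-point of $\{F=0\}\setminus\Sigma$. It lifts to the fixed locus by Proposition \ref{glue}.
\end{proof}

\end{document}
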